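# Spin random waves as true eigenfunctions: Berry's conjecture on the sphere with a white noise potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** Monochromatic Gaussian fields are the standard model for eigenfunctions of high energy. We show that this model is asymptotically exact for the spin Laplacian on the sphere perturbed by one fixed realization of white noise. For every spin and every positive coupling, almost surely the *entire* sequence of eigenfunctions converges locally to Berry's random wave and equidistributes in phase space. For spin zero, the nodal counts obey the Nazarov–Sodin law and the eigenvalues have GOE local statistics. The same holds for power-law Gaussian potentials whose Sobolev exponent lies in $[-1,-1/2)$. This threshold is sharp: above it, no subsequence of eigenfunctions equidistributes.

## 1. Introduction and Motivations

A monochromatic spin field is obtained by placing independent Gaussian coefficients on an eigenspace of the spin Laplacian of $S^2$. Lerario, Marinucci, Rossi and Stecconi [LMRS] described the geometry and topology of these fields through their scaling limit, which for fixed spin is Berry's random wave.

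Much of the interest in this limit comes from a conjecture of Berry [Be]: the individual eigenfunctions of a chaotic system, with no random coefficients, should have the same local behaviour. Three other predictions accompany it:

- quantum unique ergodicity [RS];
- a universal law for the number of nodal domains [BGSm, BoS];
- random matrix statistics for the eigenvalues [BGS].

Abert, Bergeron and Le Masson [ABL] and Ingremeau [In] formulated Berry's conjecture as convergence in law around a uniformly chosen point. This convergence is known for suitably selected vectors in degenerate toral eigenspaces [Bo, In]. Related Gaussian limits hold for Lagrangian states propagated by a noisy dynamics [IV], and for almost eigenvectors of random graphs [BS, DM]. Equidistribution is known for arithmetic eigenfunctions [Li], for random bases of spherical harmonics [Ze, Va], and after non-local perturbations [CG]. Moy [Moy] treats smoothed spectral statistics for random perturbations depending on the semiclassical parameter.

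On the sphere, smooth potentials do not produce chaos: their eigenfunctions are governed by the averages of the potential over great circles [We, MR]. See [Ve] for point perturbations.

We know of no result in the literature giving a fixed Schrödinger operator whose full sequence of eigenfunctions satisfies Berry's conjecture. We prove that the continuous Anderson Hamiltonian on $S^2$ is such an operator, and that it satisfies the three other predictions as well.

## 2. An Overview of the Main Results

### 2.1. Our Setting

Fix $s\in\mathbb Z$ and let $\mathcal T^{\otimes s}$ be the spin $s$ line bundle, with its natural metric and connection. For $s=0$ we use real-valued functions. All $L^2$ norms refer to the normalized area measure. The operator $L=\nabla^*\nabla+s^2$ has eigenvalues $\lambda_\ell=\ell(\ell+1)$, $\ell\ge|s|$. We denote the eigenspace by $\mathcal E_\ell$, its dimension by $N=2\ell+1$, and the projection onto it by $P=P_\ell$.

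Let $\xi_j$ be independent standard Gaussian vectors in the spaces of real spherical harmonics of degree $j$. For $\kappa>0$ and $\alpha\ge0$ put
$$V=\kappa\sum_{j\ge0}(1+j)^{-\alpha}\xi_j ,$$
and let $V_n$ be the sum over $j\le n$. Almost surely, $V\in H^\sigma$ exactly when $\sigma<\alpha-1$. The case $\alpha=0$ is white noise. We study the norm resolvent limit
$$H=\lim_{n\to\infty}H_n,\qquad H_n=L+V_n+\Gamma_n,$$
where the deterministic constants $\Gamma_n=O(\log n)$ are defined in Section 3. For $s=\alpha=0$ this is the Anderson Hamiltonian [AC, Mo]. Let $\mu_1\le\mu_2\le\dots$ be the eigenvalues of $H$, and $(u_k)$ an orthonormal eigenbasis.

An element $g\in SO(3)$ is a frame at the point $ge_3$. Given a section $u$ and $\rho>0$, let $u^{g,\rho}(y)$ be the coordinate of $u$ at $\exp_{ge_3}(\rho y_1ge_1+\rho y_2ge_2)$, in the unitary trivialization obtained by radial parallel transport of this frame.

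*Berry's field* $\Psi$ is the centered Gaussian field on $\mathbb R^2$ with $\mathbb E\Psi(y)\overline{\Psi(z)}=J_0(|y-z|)$. It is real for $s=0$ and circularly symmetric complex otherwise.

### 2.2. Geometry and topology of the eigenfunctions

**Theorem 1.** *Let $0\le\alpha<1/2$. For almost every $V$, every orthonormal eigenbasis of $H$ has the following properties as $k\to\infty$.*

1. *If $g$ is Haar distributed and $\rho_k=\mu_k^{-1/2}$, then $(g,u_k^{g,\rho_k})$ converges in law in $SO(3)\times C(\mathbb R^2)$ to $(g,\Psi)$, with $\Psi$ independent of $g$.*
2. *For every classical pseudodifferential operator $B$ of order zero, $\langle u_k,Bu_k\rangle$ converges to the Liouville average of the principal symbol of $B$.*

The potential is frozen here, so the only randomness in (1) is the point of observation. No subsequence is removed.

Let $D$ be the nodal domain of $\Psi$ containing the origin when $s=0$. For $t>0$, let $D_t$ be the component of $\{|\Psi|>t\}$ containing the origin, possibly empty. We write $|\cdot|$ for ordinary area.

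**Corollary 2.** *Let $0\le\alpha<1/2$. Almost surely the following hold.*

1. *If $s=0$, the number of nodal domains of $u_k$ is $(\nu+o(1))\mu_k$, where $\nu=4\pi\,\mathbb E|D|^{-1}>0$ is the Nazarov–Sodin constant of [NS].*
2. *For every $s$, every $t>0$ and all but countably many $\delta>0$, the number of components of $\{|u_k|>t\}$ with area larger than $\delta/\mu_k$ is*
$$\big(4\pi\,\mathbb E\big[|D_t|^{-1};\,|D_t|>\delta\big]+o(1)\big)\mu_k .$$
*The analogous statement holds for $\{|u_k|<t\}$.*

### 2.3. Eigenvalues

By Schur's lemma, $\mathbb E(PVP)^2=\omega_\ell^2P$ for a number $\omega_\ell>0$. For white noise, $\omega_\ell=\kappa\sqrt N$. We write $\varrho$ for the semicircle law on $[-2,2]$ and for its density.

**Theorem 3.** *Let $s=0$, $0\le\alpha<1/2$ and $|E|<2$. As $\ell\to\infty$, the point process*
$$\Big\{N\varrho(E)\Big(\frac{\mu_k-\lambda_\ell}{\omega_\ell}-E\Big):k\ge1\Big\}$$
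*converges in law to the bulk GOE process $\mathrm{Sine}_1$ of unit intensity.*

### 2.4. Sharpness of the threshold

Let $\widetilde\varphi$ be the average of $\varphi$ along great circles, viewed as a function on the unit cotangent bundle.

**Theorem 4.** *Let $\alpha>1/2$. Almost surely $\widetilde V$ is continuous, its level sets have Liouville measure zero, and every semiclassical measure of $(u_k)$ is supported on one of them.*

**Remark.** The chaos in Theorems 1 and 3 is caused by the roughness of $V$. We make no claim about Berry's conjecture for smooth negatively curved metrics. We also leave open the case $\alpha=1/2$, and the GUE statistics expected for $s\neq0$.

### 2.5. Plan of the paper

Section 3 reduces the problem to the matrix $PVP$. On the sphere, almost every direction in the space of self-adjoint operators on $\mathcal E_\ell$ is efficiently produced by a potential. Thus $PVP$ contains a GOE summand if $s=0$, and most of a GUE summand otherwise.

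Section 4 uses this hidden invariance to control all approximate eigenvectors at once. It combines intrinsic freeness [BBH] with Milman's net argument for Dvoretzky's theorem [Mi]. The idea that approximate eigenvectors may be forced to be Gaussian is due to Backhausz and Szegedy [BS], whose proof uses entropy instead.

Sections 5–7 prove the results above, and the Appendix contains two technical lemmas.

We write $X\prec Y$ if $\mathbb P(X>\ell^\varepsilon Y)\le\ell^{-p}$ for all $\varepsilon,p>0$ and all large $\ell$. We use the noncommutative Khintchine inequality: a finite sum $B=\sum g_iB_i$, with $B_i$ self-adjoint and $g_i$ independent standard Gaussians, satisfies
$$\mathbb E\operatorname{tr}B^{2p}\le(2p)^p\operatorname{tr}(\mathbb EB^2)^p,\qquad p\in\mathbb N. \tag{2.1}$$
For operators on $\mathcal E_\ell$ it gives $\|B\|\prec\|\mathbb EB^2\|^{1/2}$.

## 3. The Operator and its Clusters

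### 3.1. Construction

We use the exponential transform of [HL, MZ], keeping track of the rate of convergence. Let $Y_n$ be the solution of $\Delta Y_n=V_n-V_0$ with mean zero. Set $\Gamma_n=\mathbb E|\nabla Y_n|^2$ and $Z_n=|\nabla Y_n|^2-\Gamma_n$. The next lemma is proved in the Appendix.

**Lemma 5.** *There are a deterministic $c>0$ and random $Y,Z$ such that, almost surely,*
$$\|Y-Y_n\|_{C^{3/4}}+\|Z-Z_n\|_{C^{-1/4}}=O(n^{-c}).$$

For $u=e^{Y_n}v$, integration by parts gives
$$\langle u,H_nu\rangle=\int e^{2Y_n}|\nabla v|^2+\int T_n|v|^2,\qquad T_n=e^{2Y_n}(s^2+V_0-Z_n).$$
Multiplication $C^{3/4}\times C^{-1/4}\to C^{-1/4}$ is continuous. Hence $\phi_n=(1-\Delta)^{-1}T_n$ converges in $C^1$ at rate $n^{-c}$. The form above equals
$$q_n(v)=\int e^{2Y_n}|\nabla v|^2+\phi_n|v|^2+\nabla\phi_n\cdot\nabla|v|^2 .$$
Its coefficients converge uniformly to those of a form $q$. With random constants independent of $n$,
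$$q_n(v),\ q(v)\ \ge\ c\|\nabla v\|^2-C\|v\|^2. \tag{3.1}$$

Define $H$ by the closed form $u\mapsto q(e^{-Y}u)$ on $e^YH^1$. It has compact resolvent. For large $\mu_*$ we have $(H_n+\mu_*)^{-1}=e^{Y_n}\mathcal A_n^{-1}e^{Y_n}$, where $\mathcal A_n:H^1\to H^{-1}$ represents the uniformly coercive form $q_n(v)+\mu_*\|e^{Y_n}v\|^2$. Therefore
$$\|(H+\mu_*)^{-1}-(H_n+\mu_*)^{-1}\|=O(n^{-c}). \tag{3.2}$$
From now on $n=\ell^{p_0}$, with $p_0\ge2$ an integer so large that the right side is $O(\ell^{-20})$.

### 3.2. Reduction to one eigenspace

Put $Q=1-P$ and $R=|L-\lambda_\ell|+\ell$, and let $R_k$ be the value of $R$ on $\mathcal E_k$. For a potential $U$ write $\|U\|_R=\|R^{-1/2}UR^{-1/2}\|$.

**Lemma 6.** *Let $U$ be a centered Gaussian combination of harmonics of degree at most $n$, with covariance at most $\theta^2\,\mathrm{Id}$. Then $\|U\|_R\prec\theta\ell^{-1/2}$.*

*Proof.* The kernel of $P_k$ equals $2k+1$ on the diagonal. Hence $\mathbb E\|P_k(Uv)\|^2\le\theta^2(2k+1)\|v\|^2$. Also $\mathbb EU(x)^2\le\theta^2(n+1)^2$. Using the first bound for $k\le n$ and the second for the remaining frequencies, we get
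$$\mathbb E[UR^{-1}U]\le\theta^2\sum_{k\le n}\frac{2k+1}{R_k}+C\theta^2\le C\theta^2\log\ell .$$
Since $\operatorname{tr}R^{-p}\le C\ell^{1-p}$ for $p\ge2$, the claim follows from (2.1), applied to finite-rank compressions. ∎

**Proposition 7.** *Almost surely the following holds. Let $Hu=\mu u$ with $\|u\|=1$ and $\mu\to\infty$, and let $\lambda_\ell$ be nearest to $\mu$. Then $f=Pu/\|Pu\|$ satisfies*
$$\|u-f\|\to0,\qquad \|(PVP-\mu+\lambda_\ell+\Gamma_n)f\|\le C\ell\|V_n\|_R^2+o(1).$$

*Proof.* By (3.2), $u'=(\mu+\mu_*)(H_n+\mu_*)^{-1}u$ satisfies
$$\|u'-u\|+\|(H_n-\mu)u'\|=O(\ell^{-16}).$$
For $k\ne\ell$ we have $|\lambda_k+\Gamma_n-\mu|\ge cR_k$. Applying $R^{-1/2}Q$ to $(H_n-\mu)u'$ therefore gives
$$\|R^{1/2}Qu'\|\le C\|V_n\|_R\big(\sqrt\ell+\|R^{1/2}Qu'\|\big)+O(\ell^{-16}).$$
By Lemma 6, $\|V_n\|_R\to0$. Thus $\|R^{1/2}Qu'\|\le C\sqrt\ell\,\|V_n\|_R+O(\ell^{-16})$, which proves the first claim. For the second, apply $P$ instead and use $\|PV_nQu'\|\le\sqrt\ell\,\|V_n\|_R\|R^{1/2}Qu'\|$. Here $PV_nP=PVP$, because degrees above $2\ell$ do not contribute. ∎

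### 3.3. The cluster matrix

Let $\mathcal M$ be the space of self-adjoint operators on $\mathcal E_\ell$, with the Hilbert–Schmidt norm. Under $SO(3)$ it splits into inequivalent irreducible subspaces $\mathcal M_j$ of dimension $2j+1$. The index runs over $\mathcal J=\{0,\dots,2\ell\}$ if $s\neq0$, and over $\mathcal J=\{0,2,\dots,2\ell\}$ if $s=0$.

The map $\varphi\mapsto P\varphi P$ is equivariant. By Schur's lemma it vanishes on degrees outside $\mathcal J$, and on degree $j\in\mathcal J$ it is $\sqrt{c_j}$ times an isometry onto $\mathcal M_j$. The following estimates are proved in the Appendix.

**Lemma 8.** *For fixed $s$ and large $\ell$:*

1. *$c_j\le C\ell^{3/2}(j+1)^{-1}(N-j)^{-1/2}$.*
2. *For every $b>0$ there is $c>0$ such that $c_j\ge c$ for all but $b\ell$ indices $j\in\mathcal J$. If $s=0$, no exceptions are needed.*
3. *If $s=0$ and $\zeta$ has only degrees in $\mathcal J$, then $\|R^{-1/2}\zeta P\|_{HS}^2\le C\ell^{-1}\log\ell\,\|P\zeta P\|^2_{HS}$.*

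Let $W$ be a GOE matrix if $s=0$ and a GUE matrix otherwise, normalized by $\mathbb EW^2\to1$. It is an isotropic Gaussian vector in $\mathcal M$, with variance of order $1/N$ in each direction. Let $W_j$ be its component in $\mathcal M_j$.

Assume $\alpha<1/2$ until Section 7. Lemma 8 gives
$$\omega_\ell^2=\frac{\kappa^2}N\sum_{j\in\mathcal J}(2j+1)(1+j)^{-2\alpha}c_j\asymp\ell^{1-2\alpha},$$
$$X:=\frac{PVP}{\omega_\ell}\overset{d}{=}\sum_{j\in\mathcal J}\sqrt{d_j}\,W_j,\qquad d_j\asymp c_j\Big(\frac{\ell}{1+j}\Big)^{2\alpha}.$$
Let $X_{\rm low}$ be the part with $j<\ell^{3/4}$. Every Gaussian sum of this form has scalar mean square, by Schur's lemma. So Lemma 8(1) and (2.1) give
$$\|X_{\rm low}\|\prec\ell^{-(1-2\alpha)/8},\qquad d_j\le C\ell^{1/2}\quad(j\ge\ell^{3/4}). \tag{3.3}$$

Write $m_M(w)=N^{-1}\operatorname{tr}(M-w)^{-1}$, and let $m_\varrho$ be the Stieltjes transform of $\varrho$. We need a special case of results of Bandeira, Boedihardjo and van Handel.

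**Theorem 9** ([BBH, Theorems 2.8 and 2.10]). *Let $X_1,\dots,X_p$ be independent centered Gaussian self-adjoint $N\times N$ matrices. Assume that $\mathbb EX_i^2=1$ and that their variance in every Hilbert–Schmidt unit direction is $O(N^{-1/2})$. Then, almost surely, the normalized trace and the norm of every polynomial in the $X_i$ converge to those of the same polynomial in a free semicircular family. Moreover,*
$$|\mathbb Em_{X_1}(w)-m_\varrho(w)|\le CN^{-1/2}(\operatorname{Im}w)^{-5}.$$

In particular $\|X\|\to2$ almost surely.

## 4. Approximate Eigenvectors

Let $\gamma$ be the monochromatic spin field, that is, the Gaussian vector in $\mathcal E_\ell$ with covariance $N^{-1}\mathrm{Id}$, circularly symmetric if $s\ne0$. Write $f^g=f^{g,1/\ell}$. By [LMRS, Sections 7 and 10], $\gamma^g$ converges in law to $\Psi$ in the smooth topology.

We consider two kinds of functionals:
$$F(f)=\int_{SO(3)}\Phi(g,f^g)\,dg\qquad\text{and}\qquad F(f)=\operatorname{Re}\langle f,Bf\rangle .$$
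Here $\Phi$ is bounded and Lipschitz on $SO(3)\times C(\mathbb D)$, where $\mathbb D$ is any fixed closed disc, and $B$ is a bounded operator. Interior elliptic estimates and the identity $\int|f^g(y)|^2dg=\|f\|^2$ give
$$\int\|f^g\|_{C^1(\mathbb D)}^2\,dg\le C\|f\|^2,\qquad f\in\mathcal E_\ell. \tag{4.1}$$
Thus functionals of the first kind are Lipschitz on $\mathcal E_\ell$, uniformly in $\ell$. Those of the second kind are Lipschitz on its unit sphere. We normalize the Lipschitz constant to be at most one.

**Theorem 10.** *Fix such an $F$. Almost surely, every sequence of unit vectors $f\in\mathcal E_\ell$ with $\ell\to\infty$ and $\inf_{E\in\mathbb R}\|(X-E)f\|\to0$ satisfies $F(f)-\mathbb EF(\gamma)\to0$.*

Passing to a subsequence, we may assume that $\|(X-E)f\|\to0$ for a fixed $E\in[-2,2]$. The null sets below will not depend on $E$ or on the sequence.

### 4.1. Step 1: an invariant summand

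Fix $0<\varepsilon<1$. Let $0<b<1/2$ be small in terms of $\varepsilon$ alone, as specified in Step 3. By Lemma 8(2), we can choose $0<\tau\le1/4$ and sets $\mathcal B\subset\mathcal J$, containing all indices $j<\ell^{3/4}$, such that
$$d_j\ge\tau\quad(j\notin\mathcal B),\qquad \sum_{j\in\mathcal B}\frac{\dim\mathcal M_j}{\dim\mathcal M}\to b .$$
Put $W_{\mathcal B}=\sum_{j\in\mathcal B}W_j$. On an enlarged probability space,
$$X=X_{\rm low}+A+\sqrt\tau\,(W-W_{\mathcal B}),\qquad A\overset d=\sum_{j\ge\ell^{3/4}}(d_j-\tau1_{j\notin\mathcal B})^{1/2}W_j,$$
with $A$ independent of $W$. Define
$$r=\sqrt{1-\tau(1-b)},\qquad r'=(1+\tau b)^{-1/2},\qquad X'=r'(A+\sqrt\tau\,W).$$
Apply Theorem 9 to the normalizations of $A$, $W-W_{\mathcal B}$ and $W_{\mathcal B}$. The pairs $(X,A/r)$ and $(X,X')$ converge, in the sense of that theorem, to standard semicircular pairs with correlations $r$ and $r'$. Note that
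$$1-r'\le2b(1-r). \tag{4.2}$$

### 4.2. Step 2: spectral measures

Let $p_k$ be the orthonormal polynomials of $\varrho$. We use the free Mehler kernel [BKS],
$$\mathcal K_r(E,y)=\sum_{k\ge0}r^kp_k(E)p_k(y).$$

**Lemma 11.** *The spectral measures of $A/r$ and $X'$ at the vector $f$ converge to $\mathcal K_r(E,\cdot)\varrho$ and $\mathcal K_{r'}(E,\cdot)\varrho$, respectively.*

*Proof.* The two cases are identical. Realize the limit of $(X,A/r)$ on the full Fock space as
$$x=l_1+l_1^*,\qquad y=rx+\sqrt{1-r^2}\,(l_2+l_2^*),$$
where $l_i=l(e_i)$ are the creation operators of two orthonormal vectors. The Wick product of a word $h_1\cdots h_k$ is
$$\sum_{i=0}^kl(h_1)\cdots l(h_i)\,l(h_{i+1})^*\cdots l(h_k)^* .$$
It is multilinear, and it factors wherever two consecutive letters are orthogonal. For a unit vector $h$ repeated $k$ times, it equals $p_k(l(h)+l(h)^*)$.

Consequently $p_k(y)-r^kp_k(x)$ is a finite combination of terms $p_i(x)\,w\,p_j(x)$, where $w$ is the Wick product of a word beginning and ending with $e_2$. Each summand of such a $w$ begins with $l_2$ or ends with $l_2^*$. Moreover, $l_2^*\psi(x)l_2=\int\psi\,d\varrho$ for continuous $\psi$. Hence, for continuous $0\le\chi\le1$,
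$$\|\chi(x)\big(p_k(y)-r^kp_k(x)\big)\chi(x)\|\le C_k\|\chi\|_{L^2(\varrho)}.$$
By polynomial approximation, the same bound holds asymptotically for the matrices.

If $\chi(E)=1$, then $\chi(X)f-f\to0$. Shrinking the support of $\chi$ to $E$, we obtain $\langle f,p_k(A/r)f\rangle\to r^kp_k(E)$ for every $k$. These moments determine the limit. ∎

By symmetry assume $E=2\cos\varphi$ with $0\le\varphi\le\pi/2$, and put $e=1-r$. Summing the series gives, for $0\le\psi\le\pi$,
$$\mathcal K_r(E,2\cos\psi)=\frac{1-r^2}{|1-r\mathrm e^{i(\varphi+\psi)}|^2\,|1-r\mathrm e^{i(\varphi-\psi)}|^2}\asymp\frac{e}{(e^2+(\varphi+\psi)^2)(e^2+(\varphi-\psi)^2)} .$$
Choose a rational upper bound $K\asymp e^{-1}(e^2+\varphi^2)^{-1}$ for this function, and let
$$I=\{2\cos\psi:\ 0\le\psi\le\pi,\ |\psi-\varphi|\le\sqrt b\,e\}.$$
Since $d\varrho=\frac2\pi\sin^2\psi\,d\psi$, the same kernel estimate for $r'$ and (4.2) yield
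$$K\varrho(I)\le C\sqrt b,\qquad \int_{I^c}\mathcal K_{r'}(E,y)\,d\varrho(y)\le C\,\frac{1-r'}{\sqrt b\,e}\le C\sqrt b. \tag{4.3}$$
The constants are absolute. In particular, (4.3) holds at the edges $E=\pm2$.

### 4.3. Step 3: concentration

Partition $\mathbb R$ into finitely many intervals $\Lambda_i$, each meeting $[-2,2]$ in an interval of length in $(0,\eta]$ with midpoint $y_i$. Put
$$\Pi_i=1_{\Lambda_i}(A/r),\qquad N_i=\operatorname{rank}\Pi_i,\qquad X''=r'\Big(r\sum_iy_i\Pi_i+\sqrt\tau\,W\Big).$$
Then $N_i/N\to\varrho(\Lambda_i)>0$, and eventually $\|X''-X'\|\le2\eta$.

Let $I'\supset I$ be an open interval with $\varrho(I')\le2\varrho(I)$, and let $S$ be the range of $1_{I'}(X'')$. If $\eta$ is small enough, then eventually
$$\dim S\le3\varrho(I)N,\qquad \operatorname{dist}(f,S)^2\le C\sqrt b,\qquad\|\Pi_if\|^2\le2KN_i/N .$$
The first bound follows from Weyl's inequality, and the third from Lemma 11. For the second, take a continuous $\chi$ with $1_I\le\chi\le1_{I'}$. Choose $\eta$ so small that $\|\chi(X'')-\chi(X')\|\le\sqrt b$, and use Lemma 11 with (4.3).

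By (4.3), for $b$ small in terms of $\varepsilon$, the vector $f$ eventually belongs to
$$\mathcal S=\{v:\ \|v\|=1,\ \operatorname{dist}(v,S)\le\varepsilon,\ \|\Pi_iv\|^2\le2KN_i/N\text{ for all }i\},$$
and
$$2\dim S\cdot\log(3/\varepsilon)\le\frac{c_0\varepsilon^2N}{2K}. \tag{4.4}$$
Here $c_0$ is the absolute constant in the concentration inequality below.

Let $O$ be Haar distributed in the product of the unitary groups of the ranges of the $\Pi_i$, or of the orthogonal groups if $s=0$. Put $\widehat F(v)=\mathbb E_OF(Ov)$. For $v\in\mathcal S$, the vector $Ov$ is uniform on a product of round spheres whose Ricci curvature is at least $cN/K$. Concentration under a lower Ricci bound gives
$$\mathbb P_O\big(|F(Ov)-\widehat F(v)|>\varepsilon\big)\le2\exp(-c_0\varepsilon^2N/K).$$
The set $\mathcal S$ contains a $4\varepsilon$-net with at most $(3/\varepsilon)^{2\dim S}$ points. Both $F$ and $\widehat F$ are 1-Lipschitz on the unit sphere. So, when (4.4) holds,
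$$\mathbb P_O\Big(\sup_{O\mathcal S}|F-\widehat F|>9\varepsilon\Big)\le2\exp\Big(-\frac{c_0\varepsilon^2N}{2K}\Big).$$

Replacing $W$ by $OWO^*$ replaces $\mathcal S$ by $O\mathcal S$. It preserves $\dim S$ and the law of $(A,W)$. By Borel–Cantelli, almost surely for large $\ell$, condition (4.4) therefore implies $\sup_{\mathcal S}|F-\widehat F|\le9\varepsilon$.

The parameters $\varepsilon,b,K,I',(\Lambda_i)$ can all be taken from fixed countable sets. Hence, outside a single null set,
$$\limsup|F(f)-\widehat F(f)|\le9\varepsilon. \tag{4.5}$$

### 4.4. Step 4: the mean

Put $h_i=\|\Pi_if\|^2N/N_i\le2K$ and $\gamma_h=\sum_i\sqrt{h_i}\,\Pi_i\gamma$, with $\gamma$ independent of everything else. Rescaling each block of $\gamma_h$ to have norm $\|\Pi_if\|$ produces the law of $Of$. This changes $\gamma_h$ by $o(1)$ in mean square, because $N_i\to\infty$. Thus
$$\widehat F(f)-\mathbb E_\gamma F(\gamma_h)\to0 .$$
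It remains to compare $\gamma_h$ with $\gamma$.

Let $\psi$ be bounded and Lipschitz. By Schur's lemma $\mathbb E\psi(A/r)$ is a scalar, which tends to $\int\psi\,d\varrho$. The map $M\mapsto\psi(M)$ is Lipschitz for the Hilbert–Schmidt norm. By (3.3), for each unit vector $v$, the quantity $\langle v,\psi(A/r)v\rangle$ is therefore a $CN^{-1/4}$-Lipschitz function of standard Gaussians. Its eighth central moment is $O(N^{-2})$.

Given deterministic probability measures $\pi_\ell$ on the unit spheres, Jensen's inequality and Borel–Cantelli show that almost surely
$$\int\Big|\langle v,\psi(A/r)v\rangle-\int\psi\,d\varrho\Big|\,d\pi_\ell(v)\to0 .$$
Squeezing between Lipschitz functions extends this to $\psi=1_{\Lambda_i}$. Since $\sum_i h_iN_i/N=1$, we obtain, uniformly in the possible weights $h$,
$$\int\Big|\Big\langle v,\sum_ih_i\Pi_iv\Big\rangle-1\Big|\,d\pi_\ell(v)\to0. \tag{4.6}$$

If $F$ is of the second kind, take $\pi_\ell$ uniform on an orthonormal basis diagonalizing $F$. Then (4.6) gives $\mathbb E_\gamma F(\gamma_h)-\mathbb EF(\gamma)\to0$.

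If $F$ is of the first kind, write $f^g(y)=\sqrt N\langle v_{g,y},f\rangle$, where $\|v_{g,y}\|=1$. For rational points $y,z$, apply (4.6) and polarization to $v_{g,y}$ and $v_{g,z}$, with $g$ Haar distributed. It follows that the covariance of $\gamma_h^g$ at $(y,z)$ converges to $J_0(|y-z|)$ in $dg$-measure.

The covariance operator of $\gamma_h$ is at most $2K$ times that of $\gamma$, so the Gaussian laws of the fields $\gamma_h^g$ form a tight family in $C(\mathbb D)$. These laws therefore converge to that of $\Psi$ in $dg$-measure. Again $\mathbb E_\gamma F(\gamma_h)-\mathbb EF(\gamma)\to0$.

Combining this with (4.5) and letting $\varepsilon\to0$ proves Theorem 10. ∎

## 5. Proof of Theorem 1 and Corollary 2

### 5.1. Equidistribution and local convergence

Let $f_k$ be associated with $u_k$ by Proposition 7. Lemma 6 gives $\ell\|V_n\|_R^2\prec1$, whereas $\omega_\ell\asymp\ell^{1/2-\alpha}$. So Theorem 10 applies to the whole sequence $(f_k)$.

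For an operator $B$ of order zero we obtain
$$\langle u_k,Bu_k\rangle-N^{-1}\operatorname{tr}(PBP)\to0 .$$
Averaging $B$ over $SO(3)$ does not change this trace. The averaged operator has constant principal symbol, equal to the Liouville average of the symbol of $B$. It is therefore this constant plus a compact operator. This proves (2), simultaneously for all $B$ by separability in operator norm.

Using countably many $\Phi$, Theorem 10 also gives (1) for $f_k$, at scale $1/\ell$.

To pass to $u_k$, note that $v=e^{-Y}u_k$ solves $q(v,w)=\mu_k\langle e^Yv,e^Yw\rangle$ for all $w\in H^1$. In the rescaled charts this is a uniformly elliptic system in divergence form. Its leading coefficients are uniformly Hölder and its other coefficients are uniformly bounded. The interior $W^{1,4}$ estimate and Sobolev embedding give
$$\int\|u_k^g\|^2_{C^{1/2}(\mathbb D)}\,dg\le C .$$
By (4.1) the same bound holds for $f_k$. On the other hand,
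$$\int\|u_k^g-f_k^g\|_{L^2(\mathbb D)}^2\,dg=|\mathbb D|\,\|u_k-f_k\|^2\to0 .$$
By interpolation, $\sup_{\mathbb D}|u_k^g-f_k^g|\to0$ in $dg$-measure. Since $\ell\rho_k\to1$, this proves (1). ∎

### 5.2. Counting components

Let $s=0$ and let $\Omega$ be a nodal domain of $u_k$. Testing the equation with $w=e^{-Y}u_k1_\Omega\in H^1$ and using (3.1), we get $\|w\|_{H^1}^2\le C\mu_k\|w\|^2$. Also
$$\|w\|^2\le C|\Omega|^{1/2}\|w\|_{L^4}^2\le C|\Omega|^{1/2}\|w\|\,\|w\|_{H^1}.$$
Hence $\mu_k|\Omega|\ge c$.

Let $\Omega_g$ be the nodal domain containing $ge_3$. The nodal count divided by $\mu_k$ equals
$$4\pi\int_{\{u_k(ge_3)\ne0\}}\frac{dg}{\mu_k|\Omega_g|},$$
and the integrand is uniformly bounded. By Theorem 1 and Skorokhod's representation, it suffices to prove $\mu_k|\Omega_g|\to|D|$ when the rescaled functions converge locally uniformly to a typical sample of $\Psi$.

Such a sample has zero as a regular value and does not vanish at the origin. Every compact connected subset of $D$ containing the origin eventually lies in the rescaled $\Omega_g$. Thus $\liminf\mu_k|\Omega_g|\ge|D|$. If $D$ is bounded, then $\Psi$ has the opposite sign on the boundary of every sufficiently thin tubular enlargement of $D$. This gives the matching upper bound.

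If $D$ is unbounded, it suffices to show $|D|=\infty$. By stationarity and mass transport,
$$\mathbb E\big[\operatorname{length}(\partial D)/|D|;\ |D|<\infty\big]$$
is at most twice the mean nodal length per unit area, which is finite. But if $D$ is unbounded and has finite area, its boundary meets the circle of radius $t$ about the origin for all $t$ outside a set of finite measure. Its perimeter is then infinite, so this event has probability zero.

This proves the convergence in (1). The same argument for Gaussian spherical harmonics identifies the limit with the constant of [NS], which is positive.

The proof of (2) is the same, using the level set $\{|\Psi|=t\}$. This set is almost surely regular and has finite mean length per unit area. The integrand is now bounded by $1/\delta$, and we exclude the atoms of the law of $|D_t|$. ∎

## 6. Proof of Theorem 3

Throughout this section $s=0$. Splitting a small GOE summand off a correlated matrix is a standard route to universality; see [AEK]. Here the relevant matrix depends nonlinearly on the potential, and the nonlinear part cannot be discarded at the scale of the level spacing. We therefore split twice. We use the following results.

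**Theorem 12** ([LY, Theorem 3.3], [LSY, Theorem 2.2]). *Fix $\delta>0$ and a bounded open interval $I$. Let $\eta_0\ge N^{\delta-1}$ and $N^\delta\eta_0\le t\le N^{-\delta}$. Let $M_0$ be deterministic and real symmetric, with $\|M_0\|\le N^C$ and*
$$c\le\operatorname{Im}m_{M_0}(w)\le C\qquad(\operatorname{Re}w\in I,\ \eta_0\le\operatorname{Im}w\le10).$$
*Let $m_t$ be the Stieltjes transform solving $m_t(w)=m_{M_0}(w+tm_t(w))$, and $\varrho_t$ the corresponding density. Then, at energies in a compact subset of $I$:*

1. *$|m_{M_0+\sqrt tW}(w)-m_t(w)|\prec(N\operatorname{Im}w)^{-1}$ for $N^{\delta-1}\le\operatorname{Im}w\le10$.*
2. *The fixed-energy correlation functions of $M_0+\sqrt tW$, rescaled by $N\varrho_t$, converge vaguely to those of $\mathrm{Sine}_1$.*

### 6.1. Step 1: the effective matrix

Call a potential $U=\kappa\sum_{j\le n}\theta_j(1+j)^{-\alpha}\xi_j$ *admissible* if the $\theta_j\in[0,1]$ are deterministic and $\min_j\theta_j\to1$ as $\ell\to\infty$. Put
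$$E'=E-\Gamma_n/\omega_\ell,\qquad z=\lambda_\ell+\omega_\ell E' ,$$
so that $E'\to E$. Let $G$ be the inverse of $L-z$ on the range of $Q$, extended by zero. Define
$$\Theta(U)=(1+GU)^{-1}P,\qquad M(U)=\omega_\ell^{-1}PU\Theta(U).$$
We have $\|R^{1/2}GR^{1/2}\|\le C$. By Lemma 6 and a Neumann series, these operators exist outside an event of negligible probability, and
$$\|R^{1/2}(\Theta(U)-P)\|\prec1,\qquad\|M(U)-\omega_\ell^{-1}PUP\|\prec\omega_\ell^{-1}. \tag{6.1}$$

The Schur complement of $L+U-z$ on $\mathcal E_\ell$ is $\omega_\ell(M(U)-E')$. As $z$ moves by at most one, the block $Q(L+U-z)Q$ stays invertible. The derivative of $\omega_\ell M$ with respect to $z$ is $-(\Theta-P)^*(\Theta-P)$, whose norm is $\prec\ell^{-1}$.

Now count negative directions of the Schur complement and use (3.2). The eigenvalues of $H$ within distance $1/2$ of $\lambda_\ell+\omega_\ell E$ agree, in order, with those of $\lambda_\ell+\Gamma_n+\omega_\ell M(V_n)$, up to errors $\prec\ell^{-1}$. The spacing is $\omega_\ell/N\asymp\ell^{-1/2-\alpha}$, so these errors are negligible. It suffices to treat $M(V_n)$ at the energy $E'$.

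### 6.2. Step 2: a GOE summand

Let $\zeta$ be the Gaussian potential with degrees in $\mathcal J$ such that $P\zeta P=\omega_\ell W$. By Lemma 8(2), its covariance is at most $C\omega_\ell^2/N$, and at most a constant times that of $V$. Hence, if $t$ is a negative power of $N$, every admissible $U$ can be written as
$$U=U'+\sqrt t\,\zeta,$$
with $U'$ admissible and independent of $\zeta$. Lemma 6 gives $\|\zeta\|_R\prec\omega_\ell/N$.

Put $\Theta=\Theta(U')$. The resolvent identities
$$\omega_\ell\big(M(U)-M(U')\big)=\sqrt t\,\Theta(U)^*\zeta\Theta,\qquad\Theta(U)-\Theta=-\sqrt t\,(1+GU)^{-1}G\zeta\Theta$$
imply
$$\|M(U)-M(U')-\sqrt t\,\omega_\ell^{-1}\Theta^*\zeta\Theta\|\prec t\omega_\ell/N\le CtN^{-1/2}.$$

Given $U'$, we have $\omega_\ell^{-1}\Theta^*\zeta\Theta=W+\mathcal LW$ for a linear map $\mathcal L$ on $\mathcal M$. We claim that its norm for the Hilbert–Schmidt structure satisfies $\|\mathcal L\|\prec N^{-1/2}$.

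For the term $(\Theta-P)^*\zeta P$ and its adjoint, this follows from (6.1) and Lemma 8(3). For $(\Theta-P)^*\zeta(\Theta-P)$, use (6.1) and
$$\|R^{-1/2}\zeta R^{-1/2}\|_{HS}^2\le\operatorname{tr}(\zeta^2R^{-2})\le C\ell^{-1}\|\zeta\|_{L^2}^2\le C\ell^{-1}\|P\zeta P\|_{HS}^2 .$$

Set $\epsilon=N^{-2/5}$. With overwhelming probability, the conditional covariance of $W+\mathcal LW$ lies between $(1-\epsilon)^2$ and $(1+\epsilon)^2$ times that of $W$. On an enlarged probability space we therefore have
$$\|M(U)-M_0-(1-\epsilon)\sqrt t\,W'\|\prec tN^{-1/2},\qquad M_0=M(U')+\sqrt t\,\Xi . \tag{6.2}$$
Here $W'$ is a GOE matrix independent of $M_0$. Given $U'$, the matrix $\Xi$ is centered Gaussian, with covariance at most $4\epsilon$ times that of $W$.

### 6.3. Step 3: the local law

Call a random matrix $M$ *semicircular at scale $\eta_0$* if $m_M-m_\varrho\to0$ in probability, uniformly for $\operatorname{Im}w\ge\eta_0$ and $\operatorname{Re}w$ in each compact subset of $(-2,2)$. By Vitali's theorem it suffices to check this for $\operatorname{Im}w\le10$. By Weyl's inequality, perturbations of norm $o(\eta_0)$ preserve the property.

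**Lemma 13.** *Let $0<\theta'<\theta<1$ and $\theta-\theta'\le1/4$. Suppose that $M(U)$ is semicircular at scale $N^{-\theta}$ for every admissible $U$, and take $t=N^{-\theta'}$ in (6.2). Then $M_0+(1-\epsilon)\sqrt tW'$ is semicircular at scale $N^{-9/10}$. Its eigenvalues near $E'$, rescaled by $N\varrho(E)$, converge in law to $\mathrm{Sine}_1$.*

*Proof.* We first show that $M_0$ is semicircular at scale $N^{-\theta}$. For $w$ in the corresponding domain put
$$T=|M(U')-w|^{-1},\qquad B=\sqrt t\,T^{1/2}\Xi\,T^{1/2}.$$
The hypothesis and a dyadic decomposition give $N^{-1}\operatorname{tr}T\le C\log N$, uniformly in $w$, with probability tending to one. On this event,
$$\mathbb E[B^2\mid U']\le C\epsilon t\,(N^{-1}\operatorname{tr}T)\,T\le CN^{-3/20}\log N .$$
So $\|B\|\prec N^{-3/40}$, conditionally on $U'$. The resolvent expansion gives
$$|m_{M_0}(w)-m_{M(U')}(w)|\le2\|B\|\,N^{-1}\operatorname{tr}T\to0 .$$
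A net of polynomial size makes this uniform in $w$.

Now condition on $M_0$, whose norm is polynomially bounded, and put $t'=(1-\epsilon)^2t$. Since $N^{-\theta}\ll t'\ll1$, the map $m\mapsto m_{M_0}(w+t'm)$ eventually sends
$$\{m:\ \operatorname{Im}m\ge0,\ |m-m_\varrho(w)|\le\delta\}$$
into itself. This holds for every small fixed $\delta$, uniformly for $\operatorname{Im}w>0$ and $\operatorname{Re}w$ in a compact subset of $(-2,2)$. A fixed point exists by Brouwer's theorem, and it equals $m_{t'}(w)$ by uniqueness for the free convolution equation.

Thus $m_{t'}\to m_\varrho$ and $\varrho_{t'}\to\varrho$ uniformly in the bulk. Both claims now follow from Theorem 12, since $\mathrm{Sine}_1$ is determined by its correlation functions. ∎

### 6.4. Step 4: conclusion

Put $\theta_0=(1-2\alpha)/20$ and let $U$ be admissible. By (6.1) and (3.3), the matrix $M(U)$ differs by $o(N^{-\theta_0})$ from the part of $\omega_\ell^{-1}PUP$ with $j\ge\ell^{3/4}$. The last assertion of Theorem 9 and Gaussian concentration apply to this part. Hence every admissible $M(U)$ is semicircular at scale $N^{-\theta_0}$.

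Apply Lemma 13 with $\theta=\theta_0$ and $\theta'=\theta_0/2$. The error in (6.2) is $\prec N^{-1/2-\theta_0/2}$. So every admissible $M(U)$ is semicircular at scale $N^{-1/2-\theta_0/3}$.

Apply the lemma again, to $U=V_n$, with $\theta=1/2+\theta_0/3$ and $\theta'=1/2+\theta_0/4$. The error is now $\prec N^{-1-\theta_0/4}$, which is below the level spacing. Together with Step 1, this proves Theorem 3. ∎

## 7. Proof of Theorem 4

By the Funk–Hecke formula, averaging over great circles multiplies harmonics of degree $j$ by a factor $O(j^{-1/2})$. Since $\alpha>1/2$, the series for $\widetilde V$ converges at a polynomial rate, in mean square, in a Sobolev space of positive order. The last paragraph of the proof of Lemma 5 then gives $\widetilde V_j\to\widetilde V$ uniformly, almost surely.

For almost every pair of great circles, the difference of the two values of $\widetilde V$ is a nondegenerate Gaussian variable. By Fubini's theorem, almost surely the distribution of $\widetilde V$ under Liouville measure has no atoms.

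The part of $V$ with degrees at most $\sqrt\ell$ has supremum $\prec\ell^{1/4}$. Applying Lemma 6 to the rest gives $\|V_n\|_R\prec\ell^{-3/4}$. By Proposition 7, there are real numbers $E_k$ with
$$\|(PVP-E_k)f_k\|\to0 .$$

We use Weinstein's averaging [We]. For smooth real $\varphi$, let $\varphi^\sharp$ be the average over $t\in[0,2\pi]$ of its conjugates by $\exp(it\sqrt{L+1/4})$. Then $P\varphi P=\varphi^\sharp P$. By Egorov's theorem, $\varphi^\sharp$ has order zero and principal symbol $\widetilde\varphi$, and it depends continuously on $\varphi$. The sharp Gårding inequality gives, for some fixed $p$,
$$\|P\varphi P\|\le C\sup|\widetilde\varphi|+C\ell^{-1/2}\|\varphi\|_{C^p}.$$

Apply this to $\varphi=V_m-V_j$, with $j$ fixed and $m=\lfloor\ell^\delta\rfloor$. For small $\delta>0$ the last term tends to zero almost surely. Lemma 8(1) and (2.1) also give $\|P(V-V_m)P\|\prec m^{1/2-\alpha}$. Hence
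$$\limsup_{\ell\to\infty}\|P(V-V_j)P\|\le C\sup|\widetilde V-\widetilde V_j| .$$
In particular, the $E_k$ are bounded.

Let $\mathfrak m$ be a semiclassical measure, and pass to a further subsequence on which $E_k\to E$. Then
$$\int(\widetilde V_j-E)^2\,d\mathfrak m=\lim_k\|(V_j^\sharp-E)f_k\|^2\le C\sup|\widetilde V-\widetilde V_j|^2 .$$
Letting $j\to\infty$ shows that $\mathfrak m$ is supported on $\{\widetilde V=E\}$. ∎

## Appendix A. Proof of technical lemmas

### A.1. Proof of Lemma 5

Directly, $\mathbb E\|Y_m-Y_n\|_{H^{7/8}}^2\le Cn^{-1/4}$ for $m>n$.

For $Z_n$, put $w(i,j,k)=\sum\langle\varphi,v\cdot v'\rangle^2$. Here $\varphi$ runs over an orthonormal basis of harmonics of degree $i$, and $v,v'$ run over orthonormal bases of gradients of harmonics of degrees $j,k$. Bessel's inequality and the addition formula give
$$\sum_iw(i,j,k)\le(2j+1)(2k+1),\qquad\sum_kw(i,j,k)\le(2i+1)(2j+1).$$
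By the Clebsch–Gordan rule, $w(i,j,k)=0$ unless $|j-k|\le i$. Wick's formula gives
$$\mathbb E\|Z_m-Z_n\|_{H^{-1/8}}^2\le C\sum_{j>n}\ \sum_{1\le k\le j}\ \sum_i\frac{w(i,j,k)}{(1+i)^{1/4}j^2k^2}.$$
By the first bound on $w$, the terms with $i\ge j^{1/4}$ contribute at most $C\sum_{j>n}j^{-17/16}\log j$. In the other terms $k\asymp j$, so by the second bound they contribute at most $C\sum_{j>n}j^{-5/2}$. The total is $O(n^{-c})$.

The fields $(1-\Delta)^{7/16}(Y_m-Y_n)$ and $(1-\Delta)^{-1/16}(Z_m-Z_n)$ are isotropic, so these estimates bound their pointwise variances. They belong to the first and second Wiener chaos. Hypercontractivity therefore gives the same polynomial decay for all moments of their $L^p$ norms. Sobolev embedding with large $p$ and Borel–Cantelli finish the proof. ∎

### A.2. Proof of Lemma 8

Let $t_j$ be the orthonormal polynomials for the counting measure on $\{-\ell,\dots,\ell\}$. In the basis of spin spherical harmonics, $\operatorname{diag}(t_j(m))$ is the zonal unit vector of $\mathcal M_j$. Gaunt's formula expresses $c_j$ through Wigner's $3j$ symbol:
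$$c_j=N^2\begin{pmatrix}\ell&\ell&j\\ s&-s&0\end{pmatrix}^2=\frac{N^2\,t_j(s)^2}{2j+1}.$$
Put $a_p=4^{-p}\binom{2p}p\asymp(p+1)^{-1/2}$. If $k+\ell+j=2p$ and the triangle inequalities hold, Adams' formula reads
$$\begin{pmatrix}k&\ell&j\\0&0&0\end{pmatrix}^2=\frac{a_{p-k}\,a_{p-\ell}\,a_{p-j}}{(2p+1)\,a_p}. \tag{A.1}$$
Otherwise this symbol vanishes. For $s=0$ and even $j$, it gives
$$c_j\asymp\ell^{3/2}(j+1)^{-1}(N-j)^{-1/2}\ge c .$$
This proves (1) and (2) for spin zero.

For general $s$ we use the parity $t_j(-m)=(-1)^jt_j(m)$ and the two classical recurrences for the discrete Chebyshev polynomials:
$$b_m\big(t_j(m+1)-t_j(m)\big)-b_{m-1}\big(t_j(m)-t_j(m-1)\big)=-\lambda_jt_j(m),\qquad b_m=\lambda_\ell-m(m+1),$$
$$m\,t_j(m)=\beta_{j+1}t_{j+1}(m)+\beta_jt_{j-1}(m),\qquad\beta_j^2=\frac{j^2(N^2-j^2)}{4(4j^2-1)} .$$
Put $y_j=\lambda_j/\lambda_\ell\in[0,4]$. For even $j$, the first recurrence gives $t_j(1)=(1-y_j/2)t_j(0)$. For odd $j$ we have $t_j(0)=0$, and the second recurrence at $m=0,1$ gives
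$$t_j(1)=\frac{(2j+1)\beta_j}{\lambda_\ell}\,t_{j-1}(0),\qquad\text{so}\qquad t_j(1)^2\asymp\frac{j^2(N-j)}{\ell^3}\,t_{j-1}(0)^2 .$$

Iterate the first recurrence up to $m=|s|\ge1$. For even $j$, the ratio $t_j(|s|)/t_j(0)$ is a polynomial in $y_j$ of degree $|s|$. For odd $j$, the ratio $t_j(|s|)/t_j(1)$ is a polynomial in $y_j$ of degree $|s|-1$. The coefficients of these two polynomials are bounded as $\ell\to\infty$, which proves (1).

Their leading coefficients have modulus at least $1/2$. So they are bounded below by some $c(\delta)>0$ at distance at least $\delta$ from their roots. Only $O(\sqrt\delta\,\ell+1)$ indices $j$ have $y_j$ within $\delta$ of a root. Discarding also $j<\delta\ell$ and $j>(2-\delta)\ell$ proves (2).

For (3), different degrees are orthogonal in both quadratic forms, by Schur's lemma. We may therefore take $\zeta$ of degree $j=2h$. Then
$$\|P_k\zeta P\|_{HS}^2=N(2k+1)\begin{pmatrix}k&\ell&j\\0&0&0\end{pmatrix}^2\|\zeta\|_{L^2}^2 .$$
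Put $h'=\ell-h$. The right side vanishes unless $k=\ell+2m$ with $|m|\le h$ and $m\ge-h'$. In that range, (A.1) gives
$$\frac{\|P_k\zeta P\|_{HS}^2}{\|P\zeta P\|_{HS}^2}\le C\sqrt{\frac{h+1}{h-|m|+1}}\sqrt{\frac{h'+1}{h'+m+1}}\le C\Big(\frac{h+1}{h-|m|+1}+\frac{h'+1}{h'+m+1}\Big).$$
Finally, $R_k\ge c\ell(1+|m|)$, and
$$\sum_{m=0}^{h}\frac{h+1}{(h-m+1)(m+1)}\le C\log\ell ,$$
with the same bound for $h'$. Dividing by $R_k$ and summing over $m$ proves (3). ∎
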